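\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}

\def\pf{\begin{proof}}
\def\epf{\end{proof}}
\def\k{\Bbbk}
\def\ot{\otimes}
\def\eps{\varepsilon}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Hs}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\sS}{\mathsf S}
\newcommand{\B}{\mathfrak B}
\newcommand{\ydg}{{}^{\k G}_{\k G}\mathcal{YD}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\gdim}{GKdim}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HC}{HC}
\DeclareMathOperator{\rk}{rk}
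\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Finite GK-dimension over arbitrary groups]
{On finite GK-dimensional Nichols algebras and pointed Hopf algebras over arbitrary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Gelfand-Kirillov dimension of a pointed Hopf algebra in characteristic zero is an integer or infinite. The main step concerns finitely generated connected graded Hopf algebras in the Yetter-Drinfeld category of any group, for instance Nichols algebras. If such an algebra has finite Gelfand-Kirillov dimension, then it is finitely presented and Artin-Schelter Gorenstein, and its Hilbert series is a finite product of factors $(1-t^n)^{\pm1}$.
\end{abstract}

\maketitle

\section{Introduction}

A Nichols algebra of diagonal type and finite Gelfand-Kirillov dimension has a finite root system. This was conjectured in \cite{AAH1}, and proved first in rank two \cite{AAH2}, then in rank three and in Cartan type \cite{AG1}, and finally in any rank \cite{AG2}. These results belong to a larger program, whose aim is to understand all pointed Hopf algebras of finite $\gdim$. There, even the following expectation has remained open, see \cite{Z} and \cite[Question F]{BG}:

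\begin{conjecture}\label{conj}
The Gelfand-Kirillov dimension of a Hopf algebra is an integer or infinite.
\end{conjecture}

We work in characteristic zero, and we put no restriction on the group $G$. We prove that
\begin{itemize}
\item a finitely generated connected graded Hopf algebra $R\in\ydg$ with $\gdim R<\infty$ is finitely presented and Artin-Schelter Gorenstein, and its Hilbert series is a finite product of factors $(1-t^n)^{\pm1}$, in Theorem \ref{thm:main};
\item Conjecture \ref{conj} holds for every pointed Hopf algebra, and the affine ones of finite $\gdim$ are finitely presented, in Theorem \ref{thm:pointed}.
\end{itemize}

\medbreak

The first statement is the form that finiteness of the root system takes over an arbitrary group. In that generality no PBW basis is available, and the Weyl groupoid says nothing about the Nichols algebra of a simple Yetter-Drinfeld module. But the Hilbert series always has a factorization
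\[
\Hs_R(t)=\prod_{n\ge1}(1-t^n)^{-a_n},\qquad a_n\in\Z.
\]
In diagonal type the \emph{exponents} $a_n$ count PBW generators minus truncations. We show that, in general, finite $\gdim$ forces all but finitely many of them to vanish. The conjecture of \cite{AAH1} follows, for semisimple Yetter-Drinfeld modules over any group, in Theorem \ref{thm:nichols}. Unlike the proofs in \cite{AG1,AG2}, ours uses neither the classification of finite root systems nor a computer.

\medbreak

Conjecture \ref{conj} was known for connected Hopf algebras \cite{Z} and for cocommutative ones \cite{BG}. In \cite[Theorem 5.4]{Z} the pointed case is reduced to the diagram, provided that the diagram is finitely generated. The resulting problem on diagrams is \cite[Question I]{BG}. For diagrams of diagonal type, \cite{AG2} and the description of pre-Nichols algebras in \cite{AC} give much more, outside a few exceptional families; in particular noetherianity is obtained in \cite{AHV}. Over non-abelian groups, cyclotomic factorizations had been observed in the known finite-dimensional examples, see \cite{LL}. We do not settle whether the algebras in our theorems are noetherian \cite[Question G]{BG}.

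Several ideas are borrowed from other subjects. Passing to a limit along well chosen scales is Gromov's strategy for groups \cite{G}. Lemma \ref{lem:cover} adapts the covering and triangle inequalities of Ruzsa, see \cite{TV}. Section \ref{sec:scales} is modelled on Brown's finiteness criterion \cite{Br} and on Farrell's work on duality groups \cite{F}. Lemma \ref{lem:igusa} is a twisted form of a formula of Igusa \cite{I}, and \S\ref{subsec:count} uses Shapovalov determinants, cf.~\cite{HY}.

\medbreak

The paper is organized as follows. In \S\ref{sec:pre} we use tensor products of modules to obtain three estimates on growth. In \S\ref{sec:exp} we bound the exponents of degree about $n$ in terms of the growth of $R$ near $n$. In \S\ref{sec:scales} we show that, at a scale where the growth is polynomial, $R$ behaves as a finitely presented Gorenstein algebra. The proof of Theorem \ref{thm:main} in \S\ref{sec:main} propagates this behavior from one scale to all larger ones. The rescaled Hilbert function satisfies a differential equation, and the bound from \S\ref{sec:exp} excludes its exponential solutions. The applications are in \S\ref{sec:app}.

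\section{Preliminaries}\label{sec:pre}

The base field $\k$ has characteristic zero. Our results are insensitive to extension of scalars, so we take $\k$ algebraically closed. The letter $B$ stands for positive constants, not always the same. We refer to \cite{KL} for $\gdim$ and to \cite{HS} for braided Hopf algebras.

\subsection{Graded Hopf algebras and their modules}
Until the end of \S\ref{sec:main}, $G$ is a group and $R=\bigoplus_{n\ge0}R_n$ is a graded Hopf algebra in $\ydg$ with $R_0=\k$, generated as an algebra by finitely many elements of degree $\le d_0$. We set
\[
A=R\#\k G,\qquad v(x)=\dim R_{\le x},\qquad Q_r=R/R_{>r}.
\]
Thus $\gdim R=\limsup_n\log_n v(n)$. We write $\Delta_R(x)=x^{(1)}\ot x^{(2)}$, and $g_x\in G$ for the degree of a $G$-homogeneous element $x$.

A \emph{module} is a $\Z$-graded left $R$-module $M$, bounded below and with finite-dimensional components. Its Hilbert series is $\Hs_M$. Morphisms preserve degrees, while $\Hom$ and $\Ext$ collect all degrees. A module is \emph{equivariant} if it is a graded $A$-module, as is $Q_r$. If $M$ is equivariant and $N$ is any module, then $M\ot N$ is a module, with
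\[
x(m\ot z)=x^{(1)}g_{x^{(2)}}m\ot x^{(2)}z.
\]
Filtering by degree, one sees that $M\ot R$ is free on $M\ot1$, and that $M\ot N$ is free whenever $M$ is free. If $\dim M<\infty$, then $M\ot-$ has a right adjoint, given by tensoring with a dual of $M$. Hence
\begin{equation}\label{eq:hom}
\Hom_R(M\ot N,R)\simeq M^*\ot\Hom_R(N,R)
\end{equation}
as graded spaces, naturally in $M$ and $N$. Everything applies to right modules as well, because $A^{\op}=R^{\op}\#\k G^{\op}$.

\subsection{Truncated resolutions}
Let $X\to\k$ be the bar resolution, $X_q=R\ot R_+^{\ot q}$. Let $X(r)$ be the subcomplex with terms $R\ot(R_+^{\ot q})_{\le r}$. It is a bounded complex of finitely generated free equivariant modules, and it agrees with $X$ in degrees $\le r$. Also $H_0(X(r))=\k$ for $r\ge d_0$. We put
\[
W^q(r)=H^q\Hom_R(X(r),R).
\]
This is an equivariant right module concentrated in degrees $\ge-r$.

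A complex of free modules $F$, bounded below, is the sum of a contractible complex and a minimal one, and the generators of the latter are $H_*(\k\ot_RF)$. Applied to $X(r')/X(r)$, this gives:
\begin{equation}\label{eq:gap}
\parbox{.84\textwidth}{If $\Tor^R_q(\k,\k)$ vanishes in degrees $(r,r']$ for all $q\le I$, then $X(r)\to X(r')$ induces isomorphisms on (co)homology in degrees $q<I$, after applying any additive functor.}
\end{equation}

We also need the complex
\begin{equation}\label{eq:P}
P(y,k)=(R_{>y}\to R)^{\ot k}.
\end{equation}
It is an equivariant resolution of $Q_y^{\ot k}$ of length $k$. Its terms are free, except for the last one, which vanishes in degrees $\le ky$.

\subsection{Three estimates}

\begin{lemma}\label{lem:cover}
Let $S$ be a finite-dimensional subspace of a module.
\begin{enumerate}
\item $Q_r\ot S\subseteq R_{\le r}\cdot(1\ot R_{\le r}S)$.
\item $v(r)\dim R_{\le y}S\le v(y+r)\dim R_{\le r}S$.
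\item $v(Lr)\le v(r)\big(v(4r)/v(r)\big)^L$ for $r\ge d_0$ and $L\in\N$.
\end{enumerate}
\end{lemma}
\pf
We have $x\cdot(1\ot z)=x^{(1)}\ot x^{(2)}z$. Hence $x\ot z=x^{(1)}\cdot(1\ot\cS_R(x^{(2)})z)$, which gives (1). Induction on $y$ shows that $Q_r\ot R_{\le y}S\subseteq R_{\le y}\cdot(Q_r\ot S)$, so (2) follows from (1). For (3), take $S=R_{\le3r}$ and note that $R_{\le y+2r}\subseteq R_{\le y}S$. Then (2) gives $v(y+2r)/v(y+r)\le v(4r)/v(r)$, and we iterate.
\epf

\begin{lemma}\label{lem:net}
Let $i\ge0$, $r\in\N$ and $r'=2^{i+1}r$. There is an equivariant module $M\ne0$, concentrated in degrees $[0,r'-r]$, such that for $q<i$:
\begin{enumerate}
\item The map $H_q(\k\ot_R(M\ot X(r)))\to H_q(\k\ot_R(M\ot X(r')))$ has rank at most $\dim M\cdot v(r')/v(r)^2$.
\item The maps $H_q(X(r))\to H_q(X(r'))$ and $W^q(r')\to W^q(r)$ have rank at most $v(r')v(y+r')/v(r)^2$ in degrees $\le y$, for every $y\ge0$.
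\end{enumerate}
\end{lemma}
\pf
By induction on $i$ we construct $M$, a complex $E_i\to\dots\to E_0\to M$ and morphisms of complexes
\[
M\ot X(r)_{\le i}\longrightarrow E\longrightarrow M\ot X
\]
over $\id_M$. Here $X(r)_{\le i}$ keeps the homological degrees $\le i$. Each $E_q$ is to be free, generated in degrees $[0,r']$, and of rank at most $\dim M\cdot v(r')/v(r)^2$.

For $i=0$ take $M=Q_r$ and $E_0=R$. Given $M$ and $E$ for $i$, put $s=r'$ and let $Z\subseteq E_i$ be the module of cycles. Define
\[
M'=Q_s\ot M,\qquad E'_q=Q_s\ot E_q\ \ (q\le i),\qquad E'_{i+1}=R\ot Z_{\le2s},
\]
where $z\in Z_{\le 2s}$ is sent to $1\ot z\in E'_i$. By Lemma \ref{lem:cover}(1), the image of $E'_{i+1}$ contains $Q_s\ot Z_{\le s}$. The generators of $M\ot X(r)$ have degree $\le s$, so the boundaries of the generators of $M'\ot X(r)_{i+1}$ are mapped into $Q_s\ot Z_{\le s}$. Thus the first morphism extends. The second extends because $M'\ot X$ is a resolution. Finally $\rk E'_{i+1}\le v(2s)\rk E_i$ and $\dim M'=v(s)\dim M$, which gives the bound on the ranks.

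The composite of the two morphisms is homotopic to the inclusion. For degree reasons, the second morphism and the homotopy take values in $M\ot X(r')$. So, after applying any additive functor, the map induced by $M\ot X(r)\to M\ot X(r')$ in degree $q<i$ factors through the (co)homology of $E$. This gives (1). It also gives (2), by \eqref{eq:hom}, after dividing by $\dim M$.
\epf

\begin{lemma}\label{lem:folner}
Fix $B>0$ and an integer $k>d\ge0$. The following holds for all large $K$. If $r\in\N$ and $v(Kr)\le BK^dv(r)$, then there is $y\le Kr$ such that $N=Q_y^{\ot k}$ has an equivariant submodule $N'$, concentrated in degrees $\le ky-r$, with $\dim N'\ge\frac12\dim N$.
\end{lemma}
\pf
Let $K_1=\lfloor K/(3k+1)\rfloor$. For $y=(K_1+2i)r$, $1\le i\le K_1$, the product of the ratios $v(y)/v(y-2r)$ is at most $BK^d$. So one of these $y$ satisfies
\[
1-v(y-2r)/v(y)\le\eta:=\log(BK^d)/K_1.
\]
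Let $N'$ be the largest submodule of $N$ in degrees $\le ky-r$. Then $(N/N')^*$ is the right submodule of $N^*$ generated by $S=(N_{>ky-r})^*$. Moreover
\[
\dim SR_{\le r}\le\dim N_{>ky-2r}\le(v(y)-v(y-2r))^k\le\eta^k\dim N.
\]
By Lemma \ref{lem:cover}(2) for $R^{\op}$, we get $\dim N/N'\le BK^d\eta^k\dim N$. This is at most $\frac12\dim N$ for large $K$.
\epf

\section{Exponents}\label{sec:exp}

Suppose that the grading of $R$ is refined by an $\N_0^\theta$-grading of Hopf algebras in $\ydg$. The case $\theta=1$ is allowed. Let $|\beta|$ be the original degree of $R_\beta$, and define integers $a_\beta$ by
\[
\sum_\beta\dim R_\beta\,t^\beta=\prod_{\beta\ne0}(1-t^\beta)^{-a_\beta}.
\]

\begin{proposition}\label{pro:exp}
There is $B$ such that, for all $n\ge1$,
\[
\sum_{n/2<|\beta|\le n}|a_\beta|\le B\left(\frac{v(2n)}{v(n/B)}\right)^B.
\]
\end{proposition}
\pf
After the reduction in \S\ref{subsec:red}, Lemma \ref{lem:size} bounds each term and Lemma \ref{lem:count} bounds the number of nonzero terms.
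\epf

\subsection{Reduction to a finite group and a torus}\label{subsec:red}
Replace $G$ by the subgroup generated by the support of $R_{\le d_0}$. This support is finite and stable under conjugation. So the center of $G$ has finite index, and $[G,G]$ is finite by Schur's theorem.

The statement involves only the Hilbert series, so we may degenerate $R$. The graded algebra associated to the powers of $R_+$ is generated by a space $V$ of primitive elements. A composition series of $V$ induces a lexicographic Hopf filtration. Taking the associated graded algebra once more, we may assume that $V=V_1\oplus\dots\oplus V_\theta$ with $V_i$ simple, and that $R$ is $\N_0^\theta$-graded with $V_i$ in degree $\alpha_i$. The old exponents are sums of the new ones.

Let $Z$ be a torsion-free central subgroup of finite index, and $F=G/Z$. The group $Z$ acts on $V_i$ by a character. It extends to a character $\chi_i$ of $G$, since $Z\cap[G,G]=1$. Let $q_{ij}$ be the value of $\chi_j$ on the support of $V_i$. An element $g$ of that support acts on $(V_i)_g$ by a scalar $\vartheta_i$ independent of $g$.

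Extend scalars to an algebraic closure $\mathbb K$ of $\k(z_1,\dots,z_\theta)$, and let $u\in\T=(\mathbb K^\times)^\theta$ act on $R_\beta$ by $u^\beta$. Twisting each $V_i$ by $\chi_i^{-1}$, we realize $R$, with the same braiding, over the group $F\times\T$. The component $R_\beta$ has $\T$-degree $q_\beta=\prod_iq_i^{\beta_i}$, where $q_i=(q_{ij})_j$. In the rest of this section $G=F\times\T$, and $\vartheta=(\vartheta_i)_i\in\T$.

Let $\Lambda\subset\k^\times$ be the group generated by all $q_{ij}$ and $\vartheta_i$. Its torsion subgroup is finite. Fix a common multiple $N$ of its order and of $|F|$.

For a primitive vector $\beta_0\in\N_0^\theta$ and $c\in\k^\times$, we say that $u\in\T$ is \emph{generic on $(\beta_0,c)$} if it is a generic point over $\k$ of the irreducible hypersurface $z^{\beta_0}=c$. In that case $u^\gamma\in\k$ only for $\gamma\in\Z\beta_0$.

\subsection{Twisted Hochschild homology}
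For an automorphism $\sigma$ of $R$ and a bimodule $M$, let $M_\sigma$ be $M$ with the right action twisted by $\sigma$. Recall that $\sigma$ acts trivially on $\HH_*(R,R_\sigma)$. We write $\gamma\mid\beta$ if $\beta\in\N\gamma$.

\begin{lemma}\label{lem:igusa}
Let $\sigma\in\T$ and $\beta\ne0$ with $\sigma^\beta=1$. If $\HH_q(R,R_\sigma)_\beta=0$ for $q>p$, then
\[
\Big|\sum_{\gamma\mid\beta,\ \sigma^\gamma=1}a_\gamma\Big|\le(p+1)\dim\HH_*(R,R_\sigma)_\beta.
\]
\end{lemma}
\pf
Since $\sigma^\beta=1$, the degree $\beta$ part of the twisted Hochschild complex is a cyclic module. Its cyclic homology $\HC_*$ is computed by the spaces $(R_+^{\ot l})_\beta/(1-\tau)$, placed in degree $l-1$, where $\tau$ is the signed cyclic operator twisted by $\sigma$ \cite[Ch.~2]{L}. This complex is finite. So Connes' exact sequence shows that $\HC_q=0$ for $q>p$, and that $\dim\HC_q\le\dim\HH_*(R,R_\sigma)_\beta$. It remains to compute the Euler characteristic of $\HC_*$.

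Write $i/l=i'/e$ in lowest terms. The trace of $\tau^i$ on $(R_+^{\ot l})_\beta$ is zero unless $\beta/e\in\N_0^\theta$. In that case,
\[
(-1)^{l-1}\operatorname{tr}\tau^i=(-1)^{l/e-1}\sigma^{\pm i'\beta/e}\dim(R_+^{\ot l/e})_{\beta/e},
\]
where the sign in the exponent depends only on the direction of rotation. Averaging over $i$ and summing over $l$, the Euler characteristic is
\[
\sum_{e}\frac1e\sum_{i'\in(\Z/e)^\times}\sigma^{i'\beta/e}\,[t^{\beta/e}]\log\Hs_R
=\sum_{f\gamma=\beta}\frac{a_\gamma}{f}\sum_{i\in\Z/f}\sigma^{i\gamma}
=\sum_{\gamma\mid\beta,\ \sigma^\gamma=1}a_\gamma.\qedhere
\]
\epf

The algebra $A$ is a left-right Yetter-Drinfeld module over itself, with action $x\triangleright y=x_{(2)}y\cS^{-1}(x_{(1)})$ and coaction $\Delta$. For $u\in\T$ let
\[
A^u=\bigoplus_{\beta,\ f\in F}R_\beta\,fq_\beta^{-1}u
\]
be the component of total $\T$-degree $u$. It is a graded Yetter-Drinfeld submodule with Hilbert series $|F|\Hs_R$.

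\begin{lemma}\label{lem:adj}
Let $\sigma\in\T$ and $u=\sigma q_\beta\vartheta^{-1}$. Then $\HH_*(R,R_\sigma)_\beta$ is a direct summand of $\Tor^R_*(\k,A^u)_\beta$. If $\Tor^R_*(\k,A^u)_\gamma\ne0$, then $(\sigma q_{\beta-\gamma})^{N\gamma}=1$.
\end{lemma}
\pf
The formula for $\triangleright$ makes sense on any $A$-bimodule $M$. For $x\in V$ of degree $g$ and $y'=yg^{-1}$, it reads
\[
x\triangleright y=(xy-yx)g^{-1}=xy'-y'\vartheta(x).
\]
So $\k\ot_RM=\HH_0(R,M_\vartheta)$. Both $\Tor^R_*(\k,M)$ and $\HH_*(R,M_\vartheta)$ are $\delta$-functors of $M$, and they vanish in positive degrees on $A\ot A$. For the first one, this is because $(A\ot A,\triangleright)$ is isomorphic to a tensor product of two regular $A$-modules. Hence the two functors agree, compatibly with the $\Z^\theta\times\T$-grading. As $(Rh)_\vartheta\simeq R_{h\vartheta}$ for $h\in G$, we obtain
\[
\Tor^R_*(\k,A^u)_\gamma\simeq\bigoplus_{f\in F}\HH_*(R,R_{f\sigma q_{\beta-\gamma}})_\gamma.
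\]
The $N$th power of $f\sigma q_{\beta-\gamma}$ acts in degree $\gamma$ by the scalar $(\sigma q_{\beta-\gamma})^{N\gamma}$, and it must act trivially.
\epf

\subsection{The size of an exponent}

\begin{lemma}\label{lem:size}
There is $B$ such that $|a_\beta|\le B\big(v(2|\beta|)/v(|\beta|/B)\big)^B$ for all $\beta$.
\end{lemma}
\pf
Write $\beta=j\beta_0$ with $\beta_0$ primitive, and $n=|\beta|$. Let $\sigma$ be generic on $(\beta_0,\zeta)$, where $\zeta$ is a root of unity of order $j$, and take $u$ as in Lemma \ref{lem:adj}. If $\Tor^R_*(\k,A^u)_\gamma\ne0$, then $\gamma=i\beta_0$ and $\zeta^{Ni}\in\Lambda$, so $j\mid N^2i$. Thus the generators of the minimal resolution $P$ of $A^u$ have degrees in $(n/N^2)\N_0$. In particular, those of degree $\le n$ occur only in $P_0,\dots,P_{N^2}$.

Let $w=n/(2N^2)$, and let $S$ be the span of the generators of $P_q$ of some degree $d\le n$. A cycle of degree $\le d+w$ is the boundary of a combination of generators of degree $\le d$. By minimality, it involves only generators of $P_q$ of degree $<d$. So $R_{\le w}S$ injects into $P_{q-1}$, where $P_{-1}=A^u$.

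Let $b_q$ count the generators of $P_q$ of degree $\le n$, and put $b_{-1}=|F|$. It follows that
\[
b_q\,v(w)\le(N^2+1)\,b_{q-1}\,v(2n).
\]
Lemmas \ref{lem:igusa} and \ref{lem:adj} give $|a_\beta|\le(N^2+1)\sum_{0\le q\le N^2}b_q$, which finishes the proof.
\epf

\subsection{The number of exponents}\label{subsec:count}
Let $\pi\colon A\to\k G$ be the projection. For a Yetter-Drinfeld module $Y$ over $\k G$, consider the Shapovalov map
\[
\sS_Y\colon R\ot Y\to Y\ot A,\qquad x\ot y\mapsto\pi(x_{(2)})y\ot x_{(3)}g_y\cS^{-1}(x_{(1)}).
\]
Suppose that $Y$ is a submodule of the lowest component of a graded Yetter-Drinfeld module $M$ over $A$. Then $\sS_Y$ is the composite of the action $R\ot Y\to M$, the coaction, and the projection to the lowest component. Hence
\begin{equation}\label{eq:shap}
\dim R_{\le n}Y\ge\rk\big(\sS_Y|_{R_{\le n}\ot Y}\big).
\end{equation}
Equality holds for $M=A^u$ and $Y=A^u_0$, by the counit axiom.

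Let $U$ be one of the finitely many simple Yetter-Drinfeld modules over $F$. Let $Y$ be $U$ with $\T$-degree $u$, and with $\T$ acting by the character $\gamma\in\Z^\theta$. Move $u$ to the right in the formula for $\sS_Y$. Up to a nonzero scalar and right multiplication by $u$, the restriction of $\sS_Y$ to $R_\beta\ot Y$ is then the value at $z_i=u_i/q_i^\gamma$ of a matrix $\sS_U(z)$ over $\k[z_1,\dots,z_\theta]$. This matrix involves only monomials $z^{\beta'}$ with $\beta'\le\beta$, where $\beta'$ is the degree of $x_{(1)}$. Its constant term is injective: it is the map $x\ot y\mapsto g_xy\ot xg_yg_x^{-1}$ for $u=1$ and $\gamma=0$.

\begin{lemma}\label{lem:count}
The number of $\beta$ with $n/2<|\beta|\le n$ and $a_\beta\ne0$ is at most $B\,(v(2n)/v(n))^2$.
\end{lemma}
\pf
For each $U$, choose a maximal minor of $\sS_U(z)$ on $R_{\le2n}\ot U$ that does not vanish at $0$. Its degree, with $\deg z^\beta=|\beta|$, is at most $2n\,v(2n)\dim U$. Call $(\beta_0,c)$ \emph{degenerate} if, at a point generic on $(\beta_0,c)$, some $\sS_U$ has a kernel of dimension at least $v(n)/(|F|+1)$ on $R_{\le2n}\ot U$. The corresponding power of $z^{\beta_0}-c$ divides the minor. Therefore
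\begin{equation}\label{eq:degen}
\sum_{(\beta_0,c)\text{ degenerate}}|\beta_0|\le B\,n\,v(2n)/v(n).
\end{equation}

\begin{claim}
If $a_{j\beta_0}\ne0$, $|j\beta_0|\le n$ and $\zeta^j=1$, then $(\beta_0,c)$ is degenerate for some $c\in\zeta\Lambda$.
\end{claim}

Take the least $i\mid j$ with $\zeta^i=1$ and $a_{i\beta_0}\ne0$. Put $\beta=i\beta_0$, and let $\sigma$ be generic on $(\beta_0,\zeta)$. Lemmas \ref{lem:igusa} and \ref{lem:adj} give $\Tor^R_*(\k,A^u)_\beta\ne0$ for $u=\sigma q_\beta\vartheta^{-1}$. So, for $Y=A^u_0$, the map $R\ot Y\to A^u$ is not bijective in degrees $\le n$. Both sides have the same Hilbert series. Hence the cokernel $M$ is a nonzero graded Yetter-Drinfeld module whose lowest degree is at most $n$.

Choose a simple submodule $Y'$ of the lowest component of $M$, homogeneous of some degree $\gamma\in\N_0^\theta$. The torus acts on $Y'$ by $\gamma$, and the $\T$-degree of $Y'$ is $q_\gamma^{-1}u$. Let $\kappa$ and $\kappa'$ be the dimensions of the kernels of $\sS_Y$ and $\sS_{Y'}$ in degrees $\le2n$. By \eqref{eq:shap},
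\[
\kappa=\dim M_{\le2n}\ge\dim R_{\le n}Y'\ge v(n)-\kappa'.
\]
Now $Y\oplus Y'$ has at most $|F|+1$ simple summands, and the parameters $z$ of all of them lie in $\sigma\Lambda^\theta$. The claim follows.

\smallbreak

Fix $\beta_0$. Let $J$ be the set of $j$ with $n/2<|j\beta_0|\le n$ and $a_{j\beta_0}\ne0$, and suppose that $K=|J|>0$. For $j\in J$, at most $2b$ elements $j'\in J$ satisfy $\gcd(j,j')=j/b$. Treating $b\le\sqrt K$ and $b>\sqrt K$ separately, we get $\sum_{j'\in J}\gcd(j,j')\le3j\sqrt K$. By the Cauchy-Schwarz inequality, the number of $\zeta$ with $\zeta^j=1$ for some $j\in J$ is at least
\[
\frac{(\sum_{j\in J}j)^2}{\sum_{j,j'\in J}\gcd(j,j')}\ge\frac{n\sqrt K}{6|\beta_0|}.
\]
At most $N$ roots of unity lie in a given coset of $\Lambda$. So the claim and \eqref{eq:degen} give $\sum_{\beta_0}\sqrt K\le B\,v(2n)/v(n)$, and the lemma follows by squaring.
\epf

\section{Homology at a scale}\label{sec:scales}

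\subsection{Scales}
Fix a non-principal ultrafilter on $\N$. From now on numbers, modules and maps may be sequences indexed by $j\in\N$. We omit the index. Assertions are meant for almost all $j$, and limits are taken along the ultrafilter. The integers $K,L,\dots$ and the constants implied by $O(\cdot)$ do not depend on $j$.

A \emph{scale} is a sequence of integers $n\to\infty$ such that $v(Ln)/v(n/L)=O(1)$ for every $L$. Its \emph{profile} is
\[
\bar v(x)=\lim v(xn)/v(n).
\]
Fix a scale $n$, and let $\Gamma$ be the ordered group of classes of integer sequences $\gamma=O(n)$. For a sequence $M$ of graded spaces, let $M^\flat$ be the $\Gamma$-graded space whose component of degree $\gamma$ is the ultraproduct of the spaces $(M_j)_{\gamma_j}$. The functor $\flat$ is exact. A map $f$ satisfies $f^\flat=0$ exactly when, for each $L$, it vanishes in degrees $[-Ln,Ln]$.

An equivariant module $M$ is \emph{small} if it vanishes below some degree $-Kn$ and $\dim M_{\le Ln}=O(1)$ for all $L$. In that case, for each $L$ there is $b\in[Ln,(L+1)n]$ such that $M$ vanishes in degrees $(b,b+d_0]$. Since $R$ is generated in degrees $\le d_0$, the subspace $M_{\le b}$ is then an equivariant direct summand.

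Consider the direct systems $H_q(X(Ln))$ and the inverse systems $W^q(Ln)$, indexed by $L\in\N$. By Lemma \ref{lem:net}(2),
\begin{equation}\label{eq:small}
\text{the transition maps between $L$ and $2^{q+2}L$ have small images.}
\end{equation}
A system is \emph{null} if for each $L$ there is $L'\ge L$ such that the transition map between $L$ and $L'$ vanishes, after applying $\flat$. Null systems form a Serre subcategory. The \emph{depth} of the scale $n$ is the least $q$ such that the system $W^q(Ln)$ is not null, or $\infty$ if there is none.

\subsection{A spectral sequence}
Regard the graded duals $Q_r^*\subseteq R^*$ as right modules. For a module $M$ vanishing below some degree $-Kn$, put
\[
\cT_p(M)=\varinjlim_L\Tor^R_p(Q^*_{Ln},M)^\flat,\qquad T_p=\cT_p(\k).
\]
In a given degree $\gamma\in\Gamma$, the complex $Q^*_{Ln}\ot_RX$ involves only some $X(Kn)$, and $R^*\ot_RX(Kn)$ involves only some $Q^*_{Ln}$. Therefore
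\[
T_p=\varinjlim_L\big(W^p(Ln)^*\big)^\flat.
\]
For small $M$ there is a natural isomorphism
\begin{equation}\label{eq:TM}
\cT_p(M)\simeq T_p\ot M^\flat,
\end{equation}
the tensor product being over the ultrapower of $\k$. If the degrees of $M$ are $O(n)$, this follows from \eqref{eq:hom} applied to the resolution $M\ot X$. In general, both sides are direct limits over the summands $M_{\le b}$, because $\Tor^R_p(Q^*_{Ln},M)_\gamma$ depends only on $M_{\le\gamma+Ln}$.

Finally, for $r=O(n)$, the hyperhomology spectral sequences of $Q^*_{Ln}\ot_RX(r)$ have as direct limit a first quadrant spectral sequence, natural in $r$:
\begin{equation}\label{eq:ss}
E^2_{pq}=\cT_p\big(H_q(X(r))\big)\ \Longrightarrow\ \big(W^{p+q}(r)^*\big)^\flat.
\end{equation}

\subsection{Scales of finite depth}
We say that $R$ satisfies $(D_k)$ at the scale $n$ if the following holds for every $L$:
\begin{quote}
There is a nonzero morphism $\varphi\colon M_0\to M$ of finite-dimensional equivariant modules with degrees $O(n)$, such that the composite $M_0\ot X(Ln)\to M_0\to M$ factors through a complex $P_k\to\dots\to P_0$ of finitely generated free modules, generated in degrees $O(n)$.
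\end{quote}

\begin{lemma}\label{lem:D1}
If $\bar v(x)=O(x^d)$ as $x\to\infty$ and $k>d$, then $(D_{k-1})$ holds.
\end{lemma}
\pf
Apply Lemma \ref{lem:folner} to $r=Ln$, and let $\varphi$ be the inclusion $N'\to N$. Lift it to $N'\ot X(r)\to P(y,k)$. The source is generated in degrees $\le ky$. So the image lies in the subcomplex of $P(y,k)$ generated in degrees $\le ky$, which is free of length at most $k-1$.
\epf

\begin{lemma}\label{lem:D2}
Assume $(D_k)$.
\begin{enumerate}
\item For each $L$ there is $L'$ such that the maps $H_q(X(Ln))\to H_q(X(L'n))$ and $W^q(L'n)\to W^q(Ln)$ are zero, in all degrees, for $q>k$.
\item The depth of $n$ is at most $k$.
\end{enumerate}
\end{lemma}
\pf
(1) Lift $P\to M$ to $P\to M\ot X$. The composite $M_0\ot X(Ln)\to M\ot X$ is homotopic to $\varphi\ot\iota$, where $\iota$ is the inclusion. All these maps, and the homotopy, take values in some $M\ot X(L'n)$. So $\varphi\ot\iota$ induces zero on $H_q$ and on $H^q\Hom_R(-,R)$ for $q>k$. Since $\varphi\ne0$, the assertion follows from \eqref{eq:hom}.

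(2) Otherwise, choose $L_0<\dots<L_{k+1}$ such that $\flat$ kills the consecutive transition maps of $W^0,\dots,W^k$. Take $f\colon M_0\ot X(L_{k+1}n)\to P$ as in $(D_k)$. The top component of $f$ defines a class in $H^k\Hom_R(M_0\ot X(L_{k+1}n),P_k)$. By \eqref{eq:hom}, this class lies in a sum of components of $W^k(L_{k+1}n)$ of degrees $O(n)$. So the restriction of $f$ to $M_0\ot X(L_kn)$ is homotopic to a map into $P_{\le k-1}$. Continuing in this way, the restriction to $M_0\ot X(L_0n)$ is null-homotopic. Then $\varphi=0$, a contradiction.
\epf

\begin{lemma}\label{lem:D3}
If $n$ has finite depth $m$, then $R^{\op}$ satisfies $(D_m)$.
\end{lemma}
\pf
Write $Y(L)=\Hom_R(X(Ln),R)$, and let $C(L)\supseteq W^m(Ln)$ be the cokernel of $Y(L)^{m-1}\to Y(L)^m$. Choose $L_0$ such that no transition map into $W^m(L_0n)$ is killed by $\flat$. Then choose $L_0<\dots<L_m$ such that $\flat$ kills the consecutive transition maps of $W^q$, $q<m$.

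By \eqref{eq:small}, $W^m(L_mn)$ has a finite-dimensional equivariant submodule $M_0$, with degrees $O(n)$, whose image in $W^m(L_0n)$ is nonzero. Let $M$ be the quotient of $C(L_0)$ by its components of degree above the top degree of $M_0$. The induced map $\varphi\colon M_0\to M$ is nonzero.

Given $L$, let $E$ be the complex $M_0\ot X(Ln)$ formed over $R^{\op}$. Lift $M_0\to C(L_m)$ to maps $E_0\to Y(L_m)^m$ and $E_1\to Y(L_m)^{m-1}$. Suppose that the lift has been defined up to $E_i\to Y(L_{m-i+1})^{m-i}$, where $1\le i\le m$. The generators of $E_{i+1}$ are sent to cocycles of degree $O(n)$, and these become coboundaries in $Y(L_{m-i})$. So the lift extends, after passing to $Y(L_{m-i})$. We end with a morphism from $E$ to the complex $Y(L_0)^0\to\dots\to Y(L_0)^m$, as required.
\epf

\begin{proposition}\label{pro:gor}
Let $n$ be a scale of finite depth $m$.
\begin{enumerate}
\item It has depth $m$ for $R^{\op}$ too, $(D_m)$ holds, and $W^q(Ln)$ is null for $q\ne m$.
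\item $T_p=0$ for $p\ne m$, and $T_m\ne0$.
\item For each $q$ there is $L$ such that $\Tor^R_q(\k,\k)^\flat$ vanishes in degrees $>Ln$.
\end{enumerate}
\end{proposition}
\pf
Lemmas \ref{lem:D2} and \ref{lem:D3}, applied to both $R$ and $R^{\op}$, give (1). Hence $T_p=0$ for $p\ne m$.

Consider \eqref{eq:ss} for $r=Ln$ as a spectral sequence of direct systems. By \eqref{eq:small} and \eqref{eq:TM}, the columns $p\ne m$ are null. So, modulo null systems,
\[
\cT_m\big(H_q(X(Ln))\big)\simeq\big(W^{m+q}(Ln)^*\big)^\flat.
\]
For $q=0$ this shows that $T_m\ne0$. For $q>0$ the right side is null. Using \eqref{eq:small} and \eqref{eq:TM} again, we conclude that $H_q(X(Ln))$ is null for $q>0$.

Now consider the spectral sequence
\[
\Tor^R_p\big(\k,H_q(X(Ln))\big)^\flat\ \Longrightarrow\ H_{p+q}\big(\k\ot_RX(Ln)\big)^\flat.
\]
Its rows $q>0$ are null. So $H_p(\k\ot_RX(Ln))^\flat\to\Tor^R_p(\k,\k)^\flat$ is onto for some $L$. The source vanishes in degrees $>Ln$, which proves (3).
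\epf

\section{Graded Hopf algebras of finite GK-dimension}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $G$ be a group and let $R$ be a finitely generated connected graded Hopf algebra in $\ydg$ with $\gdim R<\infty$.
\begin{enumerate}
\item $\dim\Tor_q^R(\k,\k)<\infty$ for all $q$. In particular, $R$ is finitely presented.
\item Only finitely many exponents $a_n$ are nonzero. The number $e=\sum a_n$ equals $\gdim R$, and $v(n)\sim Bn^e$ for some $B>0$.
\item $R$ is Artin-Schelter Gorenstein of some dimension $m\le e$. That is, on both sides, its graded injective dimension is $m$ and $\dim\Ext^q_R(\k,R)=\delta_{q,m}$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem \ref{thm:main}}
Fix $D\in\N$ with $v(n)=O(n^D)$, and set $D_0=20D$ and $c=D_0+\frac12$. A power of two $n$ is a \emph{record} if
\[
v(n)\le2^{ca}\,v(n/2^a)\qquad\text{whenever }1\le2^a\le n.
\]
By Lemma \ref{lem:cover}(3), a sequence of records $n\to\infty$ is a scale, and it satisfies
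\begin{equation}\label{eq:expbound}
v(Ln)\le B^Lv(n)\qquad\text{for all $L$, uniformly in $j$.}
\end{equation}
We call such a scale \emph{tame} if $\bar v(x)=O(x^{D_0})$ as $x\to\infty$. By Lemmas \ref{lem:D1} and \ref{lem:D2}, a tame scale has depth at most $D_0$.

\subsubsection{Tame scales exist}
Let $u(a)=\log_2v(2^a)$, so that $0\le u(a)\le Da+B$. Call $a\in\N$ bad if it lies in an interval $[b,b']$ of integers with $u(b')-u(b)>D_0(b'-b)$. For large $K$, the intervals that meet $[0,K]$ are contained in $[0,2K]$. Choose among them a cover of the bad $a\le K$ of multiplicity at most two. It shows that there are at most $4u(2K)/D_0\le\frac25K+B$ bad $a\le K$. So infinitely many $a$ are not bad, and the corresponding powers $2^a$ form a tame scale.

\subsubsection{Propagation}
The key step is the next statement, which we prove in \S\ref{subsec:prop}.

\begin{proposition}\label{pro:prop}
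Let $k>4c+1$ and $I>k+1$ be integers. Let $r$ be a tame scale of depth $m$, and $s=Lr$. Let $n$ be a sequence of records such that $n/r\to\infty$ and $\Tor^R_q(\k,\k)$ vanishes in degrees $(s,n]$ for $q\le I$.

Then $n$ is a tame scale of depth at most $m$. If its depth is $m$, then $2n$ is a record and $\Tor^R_q(\k,\k)$ vanishes in degrees $(s,2n]$ for $q\le I$.
\end{proposition}

Choose a tame scale $r$ whose depth $m$ is least possible, and fix $k$ and $I$ as above. By Proposition \ref{pro:gor}(3), there is $s=Lr$ such that $\Tor^R_q(\k,\k)$, $q\le I$, vanishes in degrees $(s,Kr]$ for every $K$. For a given $j$, call $n\ge s$ \emph{admissible} if it is a record and these spaces vanish in degrees $(s,n]$.

Since $D_0<c$, the sequence $\bar v(2^a)2^{-ca}$ tends to $0$. So it reaches a new strict minimum for arbitrarily large $a$, and for large such $a$ the number $2^ar$ is admissible. Hence there is an admissible sequence $r'$ with $r'/r\to\infty$.

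Suppose that, for almost all $j$, some $n\ge r'$ is admissible while $2n$ is not. By Proposition \ref{pro:prop}, $n$ is tame, and its depth is $m$ by minimality. Then $2n$ is admissible, a contradiction. So there is an index $j$ for which all powers of two $\ge r'_j$ are admissible. As $I$ is arbitrarily large, this proves (1). It also gives
\begin{equation}\label{eq:doubling}
v(2x)\le B\,v(x)\qquad\text{for all }x.
\end{equation}

\subsubsection{The Hilbert series}
Fix $k>D$, and let $s\in\N$ bound the degrees of $\Tor^R_q(\k,\k)$, $q\le k$. Take $N=Q_y^{\ot k}$ and $N'$ from Lemma \ref{lem:folner} with $r=s$. The $k$th term of the minimal resolution of $N'$ is generated in degrees $\le ky$. So the inclusion $N'\to N$ lifts to a map from this resolution to the free complex $P(y,k)_{<k}$.

Let $M$ be a finite-dimensional equivariant module, and write $b(M)=\dim\Tor^R_k(\k,M)$. Tensoring with $M$, we see that $\Tor_k^R(\k,M\ot N')\to\Tor_k^R(\k,M\ot N)$ is zero. Therefore
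\[
b(M\ot N)\le b(M\ot N/N')\le\tfrac12\,b(M)\dim N.
\]
Thus $b(N^{\ot i})\le B\,2^{-i}(\dim N)^i$.

Let $\chi_i=\sum_{q<k}(-1)^q\Hs_{\Tor^R_q(\k,N^{\ot i})}$. This is a polynomial of degree at most $iky+s$, and the absolute values of its coefficients add up to at most $B(\dim N)^i$. The minimal resolution of $N^{\ot i}$ gives
\[
|\chi_i\Hs_R-\Hs_N^i|\le B\,2^{-i}(\dim N)^i\,\Hs_R\qquad\text{on }(0,1).
\]
Put $f_i=\chi_i/\Hs_N^i$. On a small disc centered at $1$, the functions $f_i$ are holomorphic and $|f_i|\le B\,2^i$. On the radius to the left of $1$, we have $|f_i-1/\Hs_R|\le B(2/3)^i$. The harmonic measure of this radius tends to $1$ at the center. So, by the two-constants theorem, $\sum(f_{i+1}-f_i)$ converges uniformly near $1$. Hence $\Hs_R$ continues meromorphically to a neighborhood of $1$.

The P\'olya-Carlson theorem \cite{C} states that a power series with integer coefficients, convergent in the unit disc, is rational or has the unit circle as natural boundary. So $\Hs_R$ is rational. By Fatou's lemma it is a quotient of coprime polynomials in $1+t\Z[t]$.

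By Proposition \ref{pro:exp} and \eqref{eq:doubling}, the exponents are bounded. So $\Hs_R$ has no zeros or poles in the open unit disc. By Kronecker's theorem, its numerator and denominator are products of cyclotomic polynomials. Thus almost all $a_n$ vanish, and $\Hs_R(t)\sim B(1-t)^{-e}$ as $t\to1$. Karamata's Tauberian theorem completes the proof of (2).

\subsubsection{The Gorenstein property}
By (1) and \eqref{eq:gap}, $W^q(y)=\Ext^q_R(\k,R)$ for large $y$. Lemma \ref{lem:net}(2) with $r=y$, together with \eqref{eq:doubling}, bounds the dimension of this space in degrees $\le y$ independently of $y$. So it is finite-dimensional. By Proposition \ref{pro:gor}(1) at a tame scale, it is nonzero exactly for $q=m$, and likewise for $R^{\op}$. Call the two nonzero spaces $W$ and $W'$. By (2) and Lemmas \ref{lem:D1} and \ref{lem:D2}, $m\le e$.

For large $y$, let $Y=\Hom_R(X(y),R)$ and $C=\operatorname{coker}(Y^{m-1}\to Y^m)$. Then $C\supseteq W$, and $C$ has an equivariant free resolution of length $m$. Let $M$ be a finite-dimensional equivariant quotient of $C$ into which $W$ injects. For any right module $N$, the map $W\ot N\to M\ot N$ factors through $C\ot N$, which has projective dimension at most $m$. By \eqref{eq:hom}, the surjection
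\[
M^*\ot\Ext^q(N,R)\to W^*\ot\Ext^q(N,R)
\]
is therefore zero for $q>m$. So $R$ has graded injective dimension $m$ on the right, and by symmetry on the left.

Since $\k$ has a resolution by finitely generated free modules, biduality now gives $\Ext^m_{R^{\op}}(W,R)\simeq\k$. The left side has dimension $\dim W\dim W'$. This proves (3). \qed

\subsection{Proof of Proposition \ref{pro:prop}}\label{subsec:prop}
Note that $m\le D_0$, so $k>m+1$ and $I>2m+2$. Write $H_q=H_q(X(s))$.

\subsubsection{The depth}
By \eqref{eq:gap}, and by Proposition \ref{pro:gor} and Lemma \ref{lem:D2}(1) at the scale $r$,
\begin{equation}\label{eq:van}
H_q=0=W^q(s)\qquad\text{for }m<q<I,
\end{equation}
while $W^m(s)$ is nonzero in some degree $O(r)$.

From now on we work at the scale $n$. For $q<I$ we have $H_q\simeq H_q(X(\rho))$ whenever $s\le\rho\le n$. In particular, $H_q$ vanishes in degrees $\le n$ if $0<q<I$. Lemma \ref{lem:net}(2), applied to $n/2^{I+1}$, gives
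\begin{equation}\label{eq:Hq}
\dim(H_q)_{\le y}\le B\,v(y+n)/v(n)\qquad\text{for }y\ge0,\ q<I.
\end{equation}
So these modules are small, and the spectral sequence \eqref{eq:ss} of $X(s)$ has $E^2_{pq}=T_p\ot H_q^\flat$ for $q<I$. Its abutment is nonzero in total degree $m$. Hence $T_p\ne0$ for some $p\le m$, and $n$ has depth $m'\le m$. By Proposition \ref{pro:gor}(2),
\[
T_{m'}\ot H_q^\flat\simeq\big(W^{m'+q}(s)^*\big)^\flat\qquad\text{for }q\le m,
\]
with $T_{m'}\ne0$. The right side vanishes in degrees $>s$. So $H_q^\flat$ vanishes in degrees $>Kn$ for some $K$, and it is finite-dimensional.

If $m'=m$, then \eqref{eq:van} shows that $H_q^\flat=0$ for $0<q<I$. In that case the free complex $X/X(s)$ has no homology in homological degrees $\le I$ and degrees $\le2n$. The same is then true of $\k\ot_R(X/X(s))$, which is the assertion about $\Tor$.

\subsubsection{A differential equation}
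By \eqref{eq:expbound} and \eqref{eq:Hq}, the limits
\[
h(x)=\lim\frac{\Hs_R(e^{-x/n})}{v(n)},\qquad
\nu(x)=\lim\sum_{q\le m}(-1)^q\Hs_{H_q}(e^{-x/n})
\]
exist, locally uniformly, on a half-plane $\operatorname{Re}x>x_0$. The function $h$ is the Laplace transform of a positive measure $\mu\neq0$ on $[0,\infty)$, with $\mu[0,y)\le\bar v(y)\le\mu[0,y]$. By the previous step, $\nu$ is $1$ plus a finite linear combination of functions $e^{-\kappa x}$ with $\kappa\ge1$. Moreover $\nu=1$ if $m'=m$.

\begin{claim}
$\Phi=\nu/h$ is a polynomial.
\end{claim}

Let $\eps$ be a small negative power of two, independent of $j$. Put $\rho=\eps^2n$ and $\rho'=2^{k+2}\rho$. Let $M^0$ be the module of Lemma \ref{lem:net} for $\rho$ and $i=k+1$, and let $F^0$ be the minimal part of $M^0\ot X(s)$. By \eqref{eq:gap} and Lemma \ref{lem:net}(1), each $F^0_q$ with $q\le k$ is generated in degrees $[0,\rho']$. As $n$ is a record, we also get
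\[
\rk F^0_q\le\eps^{-4c}\dim M^0/v(n).
\]

Since $v(2\eps n)/v(\eps n)\le\eps^{-c}$, the pigeonhole principle gives an integer $y\in[\eps n,2\eps n]$ with
\[
1-v(y-\rho')/v(y)\le B\eps\log(1/\eps),
\]
where $B$ does not depend on $\eps$. Let $M=Q_y^{\ot k}\ot M^0$, and let $F$ be the minimal part of $M\ot X(s)$. It is a summand of $Q_y^{\ot k}\ot F^0$. So, for $q\le k$ and small $\eps$, the module $F_q$ is generated in degrees $[0,3k\eps n]$ and has rank at most $\eps^{-4c}\dim M/v(n)$.

By \eqref{eq:gap}, the generators of $F_k$ form the part of $\Tor^R_k(\k,M)$ of degree $\le n$. The resolution $P(y,k)\ot M^0$ shows that they have degree $>ky$. Hence, for small $\eps$,
\[
\rk F_k\le\dim(Q_y^{\ot k})_{>ky-\rho'}\cdot\rk F_k^0
\le\big(B\eps\log\tfrac1\eps\big)^k\eps^{-4c}\,\frac{\dim M}{v(n)}\le\eps\,\frac{\dim M}{v(n)}.
\]

Let $\chi=\sum_{q<k}(-1)^q\Hs_{\k\ot_RF_q}$. The homology of $F$ is $M\ot H_*$. So the Euler characteristic of $F_{<k}$ and \eqref{eq:van} give
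\[
\Big|\chi\Hs_R-\Hs_M\sum_{q\le m}(-1)^q\Hs_{H_q}\Big|\le\rk F_k\cdot\Hs_R
\qquad\text{on }(0,1).
\]
Set $\Phi_\eps(x)=\lim v(n)\chi(e^{-x/n})/\dim M$. The degrees of $M$ lie in $[0,3k\eps n]$. It follows that $\Phi_\eps(x)\to\nu(x)/h(x)$ as $\eps\to0$, for each real $x>x_0$.

On the other hand, $\Phi_\eps$ is entire and $|\Phi_\eps(x)|\le k\eps^{-4c}e^{3k\eps|x|}$. By Cauchy's estimates on $|x|=1/\eps$, it differs from its Taylor polynomial of degree $k$ by $o(1)$ on compact sets. A pointwise limit of polynomials of degree $\le k$ is a polynomial, so the claim follows.

\subsubsection{No exponential solutions}
Let $e=\deg\Phi$.

\begin{claim}
All roots of $\Phi$ are zero.
\end{claim}

Since $h=\nu/\Phi$, the measure $\mu$ agrees on $[0,1)$ with the inverse Laplace transform of $1/\Phi$. So $\bar v(y)\sim By^e$ as $y\to0$. Now Proposition \ref{pro:exp} gives three bounds for the exponents $a_l$:
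\begin{enumerate}
\item[(i)] For each fixed $a\ge0$, the sum of the $|a_l|$ with $2^{-a-1}<l/n\le2^{-a}$ is at most $B$, where $B$ does not depend on $a$.
\item[(ii)] The same sum is at most $B\,2^{Ba}$ uniformly in $a$ and $j$, because $n$ is a record.
\item[(iii)] The sum of the $|a_l|$ with $n/2<l\le Ln$ is at most $B^L$, by \eqref{eq:expbound}.
\end{enumerate}
Thus the measures $\sum_la_l\delta_{l/n}$ converge on compact subsets of $(0,\infty)$ to a measure $\sum_\kappa a(\kappa)\delta_\kappa$ with integer coefficients. Its total variation on each dyadic interval in $(0,1]$ is at most $B$. Choose $\kappa_0\in(\frac12,1)$ that is not the limit of a sequence $l/n$ with $a_l\ne0$.

Let $\psi(z)=1/(e^z-1)-1/z$. This function and its derivatives are bounded on $[0,\infty)$. For large real $x$,
\[
-\frac{d}{dx}\log\Hs_R(e^{-x/n})
=\frac1x\sum_{l<\kappa_0n}a_l
+\sum_{l<\kappa_0n}a_l\frac ln\,\psi\Big(\frac{lx}n\Big)
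+\sum_{l\ge\kappa_0n}\frac{a_l\,l/n}{e^{lx/n}-1}.
\]
By (iii), the last sum and each of its derivatives are $O(e^{-\kappa_0x})$, uniformly in $j$. By (ii), we can pass to the limit term by term in the middle sum, after differentiating sufficiently many times. The left side converges with all its derivatives. So $\sum_{l<\kappa_0n}a_l$ has a finite limit $e_0$. Integrating back, we obtain a polynomial $p$ such that
\[
-\frac{h'}{h}=\frac{e_0}x+\sum_{\kappa<\kappa_0}a(\kappa)\kappa\,\psi(\kappa x)+p(x)+O(e^{-\kappa_0x}).
\]

The left side is $\Phi'/\Phi+O(e^{-x})$. If $\{\cdot\}$ denotes the fractional part, then
\[
\kappa\psi(\kappa x)=-x\int_0^\infty\kappa\{y/\kappa\}e^{-xy}\,dy.
\]
By (i), the series $f(y)=\sum_{\kappa<\kappa_0}a(\kappa)\kappa\{y/\kappa\}$ converges uniformly. So $f$ is bounded and right continuous, and its Laplace transform is
\[
\frac1x\Big(\frac{e_0}x-\frac{\Phi'}{\Phi}+p\Big)+O(e^{-\kappa_0x}).
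\]
In particular $p$ is constant. A function whose Laplace transform is $O(e^{-\kappa_0x})$ vanishes almost everywhere on $(0,\kappa_0)$. Hence, if $x_1,\dots,x_e$ are the roots of $\Phi$,
\begin{equation}\label{eq:f}
f(y)=p+\int_0^y\Big(e_0-\sum_ie^{x_iz}\Big)dz,\qquad 0<y<\kappa_0.
\end{equation}

So $f$ has no jumps on $(0,\kappa_0)$. This means that
\[
\sum_{i\ge1}(\kappa/i)\,a(\kappa/i)=0\qquad\text{for all }\kappa<\kappa_0.
\]
M\"obius inversion applies, the double series being absolutely convergent by (i). It gives $a(\kappa)=0$ for $\kappa<\kappa_0$. Thus $f=0$, and \eqref{eq:f} shows that $\sum_ie^{x_iz}$ is constant. Therefore all the $x_i$ are zero.

\subsubsection{Conclusion}
We have shown that $h$ is a constant multiple of $\nu(x)x^{-e}$. So $\bar v(y)=O(y^e)$ as $y\to\infty$. As $n$ is a record, $\bar v(2^{-a})\ge2^{-ca}$ for all $a\geq0$, and hence $e\le c$. Since $e$ is an integer, $e\le D_0$, and $n$ is tame. If $m'=m$, then $\nu=1$ and $\bar v(y)=y^e$. In that case $v(2n)/v(n)\to2^e<2^c$, so $2n$ is a record. \qed

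\section{Nichols algebras and pointed Hopf algebras}\label{sec:app}

\subsection{Root systems}
Let $V=V_1\oplus\dots\oplus V_\theta\in\ydg$ be finite-dimensional, with each $V_i$ simple. Then $\B(V)$ is $\N_0^\theta$-graded, with exponents $a_\beta$. We set $a_{-\beta}=a_\beta$.

We recall two facts from \cite{AHS}, see also \cite[Ch.~13]{HS}. First, $\B(V)=K\#\B(V_i)$, where $K$ is generated by the spaces $(\ad V_i)^n(V_j)$, $j\ne i$, $n\ge0$. Second, if almost all these spaces vanish, then the reflection $\rho_iV$ is defined. Its Nichols algebra is $K\#\B(V_i^*)$, with degrees transformed by the reflection $s_i$. In terms of exponents,
\begin{equation}\label{eq:refl}
a^V_{\alpha_j+n\alpha_i}=\dim(\ad V_i)^n(V_j),\qquad a^{\rho_iV}_{s_i(\beta)}=a^V_\beta.
\end{equation}

\begin{theorem}\label{thm:nichols}
If $\gdim\B(V)<\infty$, then only finitely many $a_\beta$ are nonzero. Moreover, $V$ admits all reflections and has finitely many real roots.
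\end{theorem}

When $V$ is of diagonal type, this is the main theorem of \cite{AG2}.

\pf
Let $S=\{\beta\in\N_0^\theta:a_\beta\ne0\}$. By Proposition \ref{pro:exp} and \eqref{eq:doubling}, there is $L$ such that each range $n/2\le|\beta|\le2n$ contains at most $L$ elements of $S$. Choose $L\theta$ vectors $\omega\in\N^\theta$, each with $\max\omega_i\le2\min\omega_i$, such that any $\theta$ of them are linearly independent. Each $\omega$ defines a grading of $\B(V)$, to which Theorem \ref{thm:main}(2) applies.

So, if $\beta\in S$ is large, then for each $\omega$ there is $\beta_\omega\in S$ with $\beta_\omega\ne\beta$ and $(\beta_\omega|\omega)=(\beta|\omega)$. Necessarily $|\beta|/2\le|\beta_\omega|\le2|\beta|$. Hence $\theta$ of the $\beta_\omega$ coincide, which contradicts linear independence. Thus $S$ is finite.

By \eqref{eq:refl}, all reflections of $V$ are defined, and they again have finitely many nonzero exponents. Since $a_{\alpha_i}=\dim V_i\ne0$, every real root lies in $\pm S$.
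\epf

\subsection{Pointed Hopf algebras}

\begin{theorem}\label{thm:pointed}
Let $H$ be a pointed Hopf algebra over a field of characteristic zero. Then $\gdim H\in\N_0\cup\{\infty\}$. If $H$ is affine and $d=\gdim H$ is finite, then $H$ is finitely presented and its growth function is equivalent to $n^d$.
\end{theorem}

\pf
We use two facts from \cite[\S3]{Z}. First, $\gdim H$ is the supremum of the GK-dimensions of the affine Hopf subalgebras of $H$. Second, if $C\subseteq H$ is a finite-dimensional subcoalgebra containing $1$, then every group-like of $C^n$ is a product of $n$ group-likes of $C$.

So we may assume that $\gdim H<\infty$ and that $H$ is generated by such a $C$. Then $G=G(H)$ is finitely generated, of polynomial growth. By Gromov's theorem \cite{G}, it is nilpotent-by-finite, and hence finitely presented. Its balls $G_n$ have size comparable to $n^b$ for some $b\in\N_0$ \cite[Ch.~11]{KL}.

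The diagram of $H$ is not known to be finitely generated, so we use another filtration. Let $(C_i)$ be the coradical filtration of $C$. Give $H$ the algebra filtration generated by $G$ in degree $0$ and by $C_i$ in degree $i$. It is also a coalgebra filtration. Thus $\gr H=R\#\k G$, where $R$ is a connected graded Hopf algebra in $\ydg$. The algebra $R$ is generated by the $G$-conjugates of finitely many homogeneous elements. Also $\gdim\gr H\le\gdim H$ by \cite[Lemma 6.5]{KL}.

\begin{claim}
$R$ is finitely generated.
\end{claim}

Otherwise, some component $(R_+/R_+^2)_l$ is infinite-dimensional. Then for each $n$ there are $x_1,\dots,x_n\in R_l$, independent modulo $R_+^2$, which are conjugates of the given generators by elements of $G_n$. Choose $G$-homogeneous functionals $f_i$, supported in degree $l$, that vanish on $R_+^2$ and are dual to the $x_i$. The maps $\partial_i=(\id\ot f_i)\Delta_R$ satisfy
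\[
\partial_i(x_{i'})=\delta_{i,i'},\qquad\partial_i(xy)=x\,\partial_i(y)+\partial_i(x)\,(g_{x_i}\cdot y).
\]
For $x,y\in\k\langle x_1,\dots,x_{n-1}\rangle$ we get $\partial_n(x+yx_n)=y$. By induction, the $2^n$ monomials $x_{i_1}\cdots x_{i_p}$, $i_1<\dots<i_p$, are linearly independent. They have length $O(n^2)$ in the generators of $\gr H$. This contradicts $\gdim\gr H<\infty$, and proves the claim.

\smallbreak

By Theorem \ref{thm:main}, $R$ is finitely presented and $v(n)\sim Bn^e$ with $e\in\N_0$. Hence $\gr H$ is finitely presented, and so is $H$.

The space $R_{\le n}G_n$ is spanned by symbols of words of length $O(n)$ in $H$. So $H$ grows at least like $n^{e+b}$. For the converse we argue as in \cite[Theorem 5.4]{Z}. Let $C=C_l$. Then $\gr(C^n)$ is a graded subcoalgebra of $R\#\k G$, concentrated in degrees $\le ln$, and its component of degree zero lies in $\k G_n$. Applying $(\id\ot\pi)\Delta$, where $\pi$ is the projection onto $\k G$, we see that $\gr(C^n)\subseteq R_{\le ln}G_n$. Thus $\dim C^n\le v(ln)\,|G_n|$, and $\gdim H=e+b$.
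\epf

\end{document}
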